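\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\fa}{\mathfrak a}\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}\newcommand{\fe}{\mathfrak e}
\newcommand{\ff}{\mathfrak f}\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}\newcommand{\fj}{\mathfrak j}
\newcommand{\fk}{\mathfrak k}\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\bs}{\mathbf s}\newcommand{\bz}{\mathbf z}
\newcommand{\cP}{\mathcal P}\newcommand{\cL}{\mathcal L}
\newcommand{\tRe}{\operatorname{Re}}\newcommand{\tIm}{\operatorname{Im}}
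\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\cb}{\overline\chi}

\begin{document}
\title{The eighth moment of Hecke $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We evaluate the eighth moment of Hecke $L$-functions over an arbitrary number field, unconditionally. For conductors of norm at most $Q$ and a short archimedean average, the main term has size $Q^2(\log Q)^{16}$ and the error is $O(Q^2(\log Q)^{\epsilon})$. We also evaluate the eighth moment of the whole family of Hecke characters ordered by analytic conductor, with no restriction on the archimedean parameters.
\end{abstract}
\maketitle

\section{Introduction}

The moments of a unitary family of $L$-functions are predicted to leading order by Keating and Snaith \cite{KS}, and with all lower order terms by Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS}. For the Riemann zeta function these predictions are proved only up to the fourth moment. More is known for Dirichlet $L$-functions averaged over all moduli $q\le Q$. Huxley \cite{Hu} bounded the sixth and eighth moments by the large sieve. Conrey, Iwaniec and Soundararajan \cite{CIS} evaluated the sixth moment with a short average on the critical line, and that average was removed in \cite{CLMR6}.

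Chandee and Li \cite{CL} evaluated the eighth moment, with a smooth weight on $q$ and the same short average. They assumed GRH, and their error term is $O(Q^2(\log Q)^{15+\epsilon})$. Chandee, Li, Matom\"aki and Radziwi{\l}{\l} \cite{CLMR} proved the same statement unconditionally. Over other number fields there are large sieve inequalities and upper bounds for moments \cite{Hu,Du}, but we know of no asymptotic for the eighth moment. In this paper we extend the theorem of Chandee and Li in two directions: to every number field, and to the full range of archimedean parameters.

Fix a number field $K$ of degree $n$, with $r$ infinite places $v$ of local degrees $d_v$. Write $|\fa|$ for the norm of an ideal. The unitary characters of $G=\prod_{v}K_v^\times$ are
\[
\omega(y)=\prod_v\Big(\frac{y_v}{|y_v|}\Big)^{m_v}|y_v|^{-id_vt_v},
\]
where $t_v\in\mathbb R$, and $m_v$ lies in $\{0,1\}$ at a real place and in $\mathbb Z$ at a complex place. Put
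\[
C(\omega)=\prod_v(1+t_v^2+m_v^2)^{d_v/2},\qquad
\int_{\widehat G}\,d\omega=\frac{h_KR_K}{w_K(2\pi)^{r-1}}\sum_{(m_v)}\int\prod_v dt_v,
\]
with the usual notation for the class number, regulator and number of roots of unity.

All Hecke characters $\chi$ will be unitary and primitive. If $\chi$ has conductor $\fq=\fq_\chi$, then $\chi((\xi))=\chi_f(\xi)\chi_\infty(\xi)$ for $\xi$ prime to $\fq$. Here $\chi_\infty\in\widehat G$, and $\chi_f$ is one of the $\phi^*(\fq)$ primitive characters of $(\mathcal O_K/\fq)^\times$; see \cite[Chapter VII]{Ne}. The analytic conductor is $C(\chi)=|\fq|C(\chi_\infty)$. The Hecke characters form a countable union of lines $\chi_t=\chi|\cdot|^{-it}$, and $d\chi$ is the measure $dt$ on each line. Thus for $K=\mathbb Q$,
\[
\int|L(\tfrac12,\chi)|^8\,d\chi\qquad\text{stands for}\qquad
\sum_q\ \sideset{}{^*}\sum_{\chi\bmod q}\int|L(\tfrac12+it,\chi)|^8\,dt .
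\]

The recipe of \cite{CFKRS} predicts a mean value $\cP(\fq,\omega)$ for $|L(\frac12,\chi)|^8$, which we define in \eqref{eq:P}. Let $\kappa$ be the residue of $\zeta_K$ at $1$, and let
\[
B_\fp=\Big(1-\frac1{|\fp|}\Big)^{-7}\Big(1+\frac9{|\fp|}+\frac9{|\fp|^2}+\frac1{|\fp|^3}\Big),\qquad
a_K=\kappa^{16}\prod_\fp\Big(1-\frac1{|\fp|}\Big)^{16}B_\fp .
\]
Then, with $C=|\fq|C(\omega)$,
\begin{equation}\label{eq:lead}
\cP(\fq,\omega)=24024\,a_K\prod_{\fp\mid\fq}B_\fp^{-1}\,\frac{(\log C)^{16}}{16!}+O\big((\log 2C)^{15+\epsilon}\big).
\end{equation}

\begin{thm}\label{thm:1}
Let $1\le T\le(\log Q)^{16}$. Let $\Phi$ be a smooth function on $\widehat G$ such that $\Phi$ and each of its partial derivatives in the $t_v$ is $O((1+C(\omega)/T)^{-4})$. Then
\[
\int_{|\fq_\chi|\le Q}\Phi(\chi_\infty)\,|L(\tfrac12,\chi)|^8\,d\chi
=\sum_{|\fq|\le Q}\phi^*(\fq)\int_{\widehat G}\Phi(\omega)\cP(\fq,\omega)\,d\omega
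+O\big(Q^2T^2(\log Q)^{\epsilon}\big).
\]
\end{thm}

\begin{rem}
For fixed nonzero $\Phi\ge0$ the main term has order $Q^2(\log Q)^{16}$, so every predicted term with a positive power of $\log Q$ is confirmed. Take $K=\mathbb Q$ and $T=1$, and let $\Phi=|\Gamma(\frac14+\frac{it}2)|^8$ on the even characters and $\Phi=0$ on the odd ones. Partial summation then gives the main theorem of \cite{CL} and \cite{CLMR}, with $(\log Q)^{\epsilon}$ in place of $(\log Q)^{15+\epsilon}$.
\end{rem}

The family of all Hecke characters ordered by $C(\chi)$ is the universal family for $GL(1)$ (compare \cite{BM}). Over $\mathbb Q$ it contains every height $|t|\ll Q/q$. Summing the hybrid bound \cite[Proposition 3.2]{CLMR} over dyadic heights gives only the upper bound $Q^2(\log Q)^{17}$ for its eighth moment. We obtain an asymptotic.

\begin{thm}\label{thm:2}
Let $\Psi$ be smooth and compactly supported in $(0,\infty)$. Then
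\begin{multline*}
\int\Psi\Big(\frac{C(\chi)}Q\Big)|L(\tfrac12,\chi)|^8\,d\chi\\
=\sum_{\fq}\phi^*(\fq)\int_{\widehat G}\Psi\Big(\frac{|\fq|C(\omega)}Q\Big)\cP(\fq,\omega)\,d\omega
+O\big(Q^2(\log Q)^{75/7+\epsilon}\big).
\end{multline*}
\end{thm}

\begin{cor}\label{cor}
As $Q\to\infty$,
\[
\int_{C(\chi)\le Q}|L(\tfrac12,\chi)|^8\,d\chi\sim24024\,a_Kb_K\,Q^2\frac{(\log Q)^{16}}{16!}\int_{\widehat G}\frac{d\omega}{C(\omega)^2},
\]
where $b_K=\frac\kappa2\prod_\fp(1-|\fp|^{-1})\big(1+B_\fp^{-1}(|\fp|^{-1}-|\fp|^{-2}-|\fp|^{-3})\big)$.
\end{cor}

\begin{rem}
These results fall short of the full conjecture in two respects. The argument does not go below $Q^2$, so it gives neither the constant term nor a power saving. It also keeps the integration along the lines $\chi_t$, so it does not give the eighth moment at a single point.
\end{rem}

\subsection{A sketch of the proof}
We introduce eight shifts, in which the moment is symmetric, and multiply by their Vandermonde determinant. After Fourier inversion we have the average of an alternating combination of products of eight character sums, of lengths $Q^{1/2}e^{x_1},\dots,Q^{1/2}e^{x_8}$. This is an analogue of the Schur function expansion used by Bump and Gamburd \cite{BG} for random matrices and by Sawin \cite{Sa} over function fields.

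Suppose that $x$ is not close to $0$. We apply the functional equation to the four longest sums, and obtain two Dirichlet polynomials shorter than $Q^2$. We then switch to the complementary divisor as in \cite{CIS,CL}, and bound the new moment by the hybrid large sieve as in \cite{CLMR}. The Vandermonde factor allows only one of the four variables in each polynomial to sit at the pole of $\zeta_K$. Hence there is no off-diagonal main term to compute, which is what makes a general field manageable.

For $x$ close to $0$ we use the large sieve directly. By Cauchy's determinant identity, the Vandermonde factor removes the powers of $\log Q$ from the norm of the coefficients.

For Theorem \ref{thm:2} we also need a large sieve over the whole region $C(\chi)\le Q$ with no logarithmic loss. The characters with large archimedean conductor form a sparse part of this region. There we save further logarithms by taking small prime factors out of the Dirichlet polynomial, in the spirit of \cite{MR}.

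\section{Notation and preliminary lemmas}

Implied constants may depend on $K$, on $\epsilon$ and on a large number $A$. We write $V(\alpha)=\prod_{i<j}(\alpha_i-\alpha_j)$ in any number of variables, and $K_\infty=K\otimes\mathbb R$. Note that
\begin{equation}\label{eq:meas}
C(\chi_t)\ll C(\chi)(1+|t|)^n,\qquad \int_{C(\omega)\le U}d\omega\ll U(\log 2U)^{r-1}\quad(U\ge1).
\end{equation}
Let $d_K$ be the discriminant. Let $\Gamma_v(s)$ be $\pi^{-s/2}\Gamma(s/2)$ at a real place and $(2\pi)^{-s}\Gamma(s)$ at a complex place. Define
\[
g(s;y,\omega)=e^{s^2}(|d_K|y)^{s/2}\prod_v\frac{\Gamma_v(\frac12+s+it_v+|m_v|/d_v)}{\Gamma_v(\frac12+it_v+|m_v|/d_v)},
\]
and $\Xi(s,\chi)=g(s;|\fq_\chi|,\chi_\infty)L(\frac12+s,\chi)$. Hecke's functional equation reads
\begin{equation}\label{eq:FE}
\Xi(s,\chi)=\varepsilon_\chi\,\Xi(-s,\cb),\qquad|\varepsilon_\chi|=1,
\end{equation}
and $\Xi$ is entire unless $\chi=|\cdot|^{-it}$. By Stirling's formula,
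\begin{equation}\label{eq:g}
g(s;y,\omega)\ll_A(yC(\omega))^{\tRe s/2}e^{-|\tIm s|}\qquad(-\tfrac14\le\tRe s\le A).
\end{equation}
This persists for $|\tIm t_v|\le\frac18$, and so it holds for every derivative of $g$ in $\log y$ and the $t_v$.

For $\bs,\bz\in\mathbb C^4$ put $\sigma_\bs(\fn)=\sum_{\fn_1\fn_2\fn_3\fn_4=\fn}\prod_i|\fn_i|^{-s_i}$ and $\tau_4=\sigma_{\mathbf 0}$. Comparing Euler products gives
\begin{equation}\label{eq:Z}
\mathcal Z_\fq(\bs,\bz):=\sum_{(\fn,\fq)=1}\frac{\sigma_\bs(\fn)\sigma_\bz(\fn)}{|\fn|}=\mathcal A_\fq(\bs,\bz)\prod_{i,j}\zeta_K(1+s_i+z_j).
\end{equation}
When all real parts are at least $-\frac15$, the factor $\mathcal A_\fq$ is holomorphic and is $\ll\prod_{\fp\mid\fq}(1+|\fp|^{-3/5})^{16}$. For a partition $\{1,\dots,8\}=I\sqcup J$ with $|I|=4$, let
\[
\mathcal Q_I(\alpha)=\prod_{i\in I}g(\alpha_i;|\fq|,\omega)\prod_{j\in J}g(-\alpha_j;|\fq|,\overline\omega)\ \mathcal Z_\fq\big((\alpha_i)_{i\in I},(-\alpha_j)_{j\in J}\big).
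\]
Each $V(\alpha)\mathcal Q_I(\alpha)$ is holomorphic for $|\tRe\alpha_i|\le\frac15$. Their sum is antisymmetric, and hence divisible by $V$. We may therefore define
\begin{equation}\label{eq:P}
\cP(\fq,\omega)=\lim_{\alpha\to0}\sum_I\mathcal Q_I(\alpha).
\end{equation}
To get \eqref{eq:lead} for large $C$, apply Cauchy's formula on the circle $\alpha=z(1,2,\dots,8)$, $|z|=1/\log C$. On this circle,
\[
\mathcal Q_I(\alpha)=a_K\prod_{\fp\mid\fq}B_\fp^{-1}\,\frac{C^{(\sum_I\alpha_i-\sum_J\alpha_j)/2}}{\prod_{I\times J}(\alpha_i-\alpha_j)}+O\big((\log C)^{15+\epsilon}\big).
\]
The sum over $I$ of the fraction is entire, with value $24024(\log C)^{16}/16!$ at $0$ (see \cite{CFKRS}).

We begin with orthogonality. For a Schwartz function $F$ on $\widehat G$, put $\widehat F(y)=\int F(\omega)\omega(y)\,d\omega$.

\begin{lem}\label{lem:orth}
If the fractional ideal $\fa$ is prime to $\fr$, then
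\[
\int_{\fq_\chi\mid\fr}F(\chi_\infty)\chi(\fa)\,d\chi=\phi(\fr)\sum_{\substack{\xi\in K^\times,\ (\xi)=\fa\\ \xi\equiv1\bmod\fr}}\widehat F(\xi).
\]
\end{lem}

\begin{proof}
The $\xi\equiv1\bmod\fr$ form a discrete subgroup of the product of $G$ and the group of ideals prime to $\fr$. The dual of the quotient is the group of $\chi$ with $\fq_\chi\mid\fr$. So the identity holds up to a constant, by Poisson summation. For $\fr=1$ the measure $d\omega$ is the density of the $\chi_\infty$, since each $\omega$ trivial on the units occurs $h_K$ times. In general the unramified characters have index $\phi(\fr)$.
\end{proof}

Next comes the large sieve. The reduction to additive characters follows Huxley \cite{Hu} and Gallagher \cite{Ga}. We treat all archimedean ranges at once.

\begin{lem}\label{lem:LS}
If $1\le R\le Q$ and $\sum|a(\fn)|<\infty$, then
\[
\int_{\substack{C(\chi)\le Q\\ |\fq_\chi|\le R}}\Big|\sum_\fn a(\fn)\chi(\fn)\Big|^2d\chi\ll\sum_\fn\Big(Q^2\Big(\frac RQ\Big)^{1/n}+|\fn|\Big)|a(\fn)|^2 .
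\]
\end{lem}

\begin{proof}
Choose an integrable $k\ge0$, with $k\ge1$ on $[-1,1]$, such that $\int k(t)y^{it}dt=0$ unless $\frac12<y<2$. After enlarging $Q$ by a constant factor, we may replace $\chi$ by $\chi_t$ and integrate against $k(t)$. Dyadic blocks of $|\fn|$ which are not adjacent are then orthogonal. It therefore suffices to treat one block $|\fn|\asymp Y^n$ and one ideal class. Write $\fn=\nu\fa^{-1}$, where $\fa$ is fixed, $\nu\in\fa$ and $|\nu_v|\asymp Y$ for all $v$. Put $a_\nu=a(\fn)$.

For each $\fq$ choose $\pi\in\fa$ with $\pi\fa^{-1}$ prime to $\fq$. Up to a unimodular factor independent of $\nu$, we have $\chi(\fn)=\chi_f(\nu/\pi)\chi_\infty(\nu/Y)$. The characters with a given $\chi_f$ form a coset of the unramified ones. So the image $\mu$ of $d\chi$ on this coset, under $\chi\mapsto\chi_\infty$, gives bounded mass to each unit box of $\widehat G$.

Fix $F\in C_c^\infty(G)$ equal to $1$ at all the points $\nu/Y$. For $c\in L^2(\mu)$ supported on $C(\omega)\le U$, let
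\[
h(y)=F(y)\int c(\omega)\omega(y)\,d\mu(\omega).
\]
The kernel $\int|F|^2\omega\overline{\omega'}\,dy$ decays rapidly in $\omega\overline{\omega'}$, so Schur's test gives $\|h\|_2\ll\|c\|_2$. Let $\Delta_v$ be the Laplacian of $K_v$. The operator $\prod_v(1-\Delta_v)^{d_v}$ takes $F\omega$ to a finite sum of terms $p(\omega)F_1\omega$, with $F_1\in C_c^\infty(G)$ fixed and $p(\omega)\ll C(\omega)^2$. Put $P(\beta)=\prod_v(1+|\beta_v|)^{d_v}$. By Plancherel, the Fourier transform $h^\vee$ on $K_\infty$ satisfies
\[
\int|h^\vee(\beta)|^2\big(1+P(\beta)/U\big)^4d\beta\ll\|c\|_2^2 .
\]
Apply Fourier inversion and Cauchy--Schwarz to $\sum b_\nu h(\nu/Y)$. By duality, for any $b_\nu$,
\[
\int_{C(\omega)\le U}\Big|\sum_\nu b_\nu\omega(\nu)\Big|^2d\mu\ll Y^n\int_{K_\infty}\Big|\sum_\nu b_\nu e(\Tr\beta\nu)\Big|^2\Big(1+\frac{P(Y\beta)}U\Big)^{-4}d\beta .
\]

We take $b_\nu=a_\nu\chi_f(\nu/\pi)$ and $U=Q/|\fq|$. Let $\fa^*$ be the dual lattice of $\fa$, and let $S(\alpha)=\sum a_\nu e(\Tr\alpha\nu)$. For $\rho\in K$, let $\fq(\rho)$ be its annihilator modulo $\fa^*$. By Gauss sums and orthogonality, the sum over primitive $\chi_f$ of the last square is at most $\sum|S(\rho+\beta)|^2$, taken over $\rho\in K/\fa^*$ with $\fq(\rho)=\fq$. Unfolding, the integral in the lemma is
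\begin{equation}\label{eq:unfold}
\ll Y^n\int_{K_\infty/\fa^*}|S(\alpha)|^2\sum_{\substack{\rho\in K\\|\fq(\rho)|\le R}}\Big(1+\frac{H(\rho)}Q\Big)^{-4}d\alpha,\qquad H(\rho)=|\fq(\rho)|\,P(Y(\alpha-\rho)).
\end{equation}

We count the $\rho$ in this sum with $H(\rho)\le Q'$, where $Q'\ge Q$. By Minkowski's theorem there is a nonzero $\gamma\in\fq(\rho)$ with
\[
|\gamma_v|\ll\frac{H(\rho)^{1/n}}{1+Y|\alpha_v-\rho_v|}\qquad\text{for all }v.
\]
Its norm is $O(R)$, so $|\gamma_{w}|\ll R^{1/n}$ at some place $w$. Thus $(\gamma,\delta)=(\gamma,\gamma\rho)$ is a point of $\mathcal O_K\times\fa^*$ in one of the $r$ convex bodies
\[
|\gamma_w|\ll R^{1/n},\qquad|\gamma_v|\ll Q'^{1/n},\qquad|\gamma_v\alpha_v-\delta_v|\ll Q'^{1/n}/Y .
\]
Each has volume $\ll Q'^2(R/Q')^{1/n}Y^{-n}$. If all lattice points of such a body are proportional over $K$, it gives at most one $\rho$. Otherwise, multiply two independent points by an integral basis. This gives $2n$ independent lattice points in a bounded dilate of the body, so by Minkowski's second theorem the number of lattice points is $O(\text{volume})$.

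Summing over $Q'=2^jQ$, the sum in \eqref{eq:unfold} is $\ll1+Q^2(R/Q)^{1/n}Y^{-n}$. Parseval's identity completes the proof.
\end{proof}

\begin{lem}\label{lem:eight}
Let $\mathcal F$ be a measurable set of characters with $C(\chi)\asymp Q$. Then
\begin{equation}\label{eq:afe}
\int_{\mathcal F}|L(\tfrac12,\chi)|^8d\chi\ll1+\sup_a\int_{\mathcal F}\Big|\sum_\fn a(\fn)\chi(\fn)\Big|^2d\chi,
\end{equation}
where the supremum is over $|a(\fn)|\le\tau_4(\fn)|\fn|^{-1/2}\min(1,Q^2/|\fn|)$. Consequently,
\begin{equation}\label{eq:eight}
\int_{C(\chi)\le Q}|L(\tfrac12,\chi)|^8d\chi\ll Q^2(\log2Q)^{16}.
\end{equation}
\end{lem}

\begin{proof}
Let $I(\chi)=\frac1{2\pi i}\int_{(1)}\Xi(s,\chi)^4\frac{ds}s$. By \eqref{eq:FE}, $L(\frac12,\chi)^4=I(\chi)+\varepsilon_\chi^4\overline{I(\chi)}$, apart from residues of size $O((1+|t|)^{-1})$ when $\chi=|\cdot|^{-it}$. We split the Dirichlet series in $I(\chi)$ at $|\fn|=Q^2$, as in Ramachandra's method (see \cite[\S3]{CLMR}). In the initial part we move to $\tRe s=-\frac14$, crossing the pole at $0$. Now \eqref{eq:g} and Minkowski's inequality give \eqref{eq:afe}. Lemma \ref{lem:LS} and a dyadic sum give \eqref{eq:eight}.
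\end{proof}

We now describe the coefficients produced by the Vandermonde factor. Let $f_1,\dots,f_4$ be smooth and supported in $[\frac12,2]$, with Mellin transforms $\widetilde f_i$. Let $Y_1,\dots,Y_4\ge\frac12$. We call
\begin{equation}\label{eq:alt}
a(\fn)=\frac1{\sqrt{|\fn|}}\,\frac1{(2\pi i)^4}\int V(\bs)\prod_{i=1}^4\widetilde f_i(s_i)Y_i^{s_i}\ \sigma_\bs(\fn)\,d\bs
\end{equation}
an \emph{alternating sequence}, with sides $Y_i$ and length $M_a=Y_1Y_2Y_3Y_4$. It is supported on $|\fn|\asymp M_a$, and $a(\fn)\ll\tau_4(\fn)|\fn|^{-1/2}$. We put $S_a(\chi)=\sum a(\fn)\chi(\fn)$. All our estimates involve only finitely many derivatives of the $f_i$. By multilinearity, they depend polynomially on the size of those derivatives.

\begin{lem}\label{lem:l2}
An alternating sequence satisfies $\sum|a(\fn)|^2\ll(\log\log(100+M_a))^4$.
\end{lem}

\begin{proof}
Insert \eqref{eq:alt} twice, with variables $\bs$ and $\bz$ of real part $\lambda=1/\log(100+M_a)$. The sum over $\fn$ is $\mathcal Z_1(\bs,\bz)$. By \eqref{eq:Z} and Cauchy's identity
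\[
\frac{V(\bs)V(\bz)}{\prod_{i,j}(s_i+z_j)}=\det\Big(\frac1{s_i+z_j}\Big),
\]
the integrand is bounded by a rapidly decreasing function times $\sum_{\pi\in S_4}\prod_i|s_i+z_{\pi(i)}|^{-1}$. The integral is therefore $O(\log^4(1/\lambda))$.
\end{proof}

For $Y\ge0$ define $\cL_Y(\psi)\ge0$ by
\[
\cL_Y(\psi)^2=\int_{-\infty}^\infty\frac{|L(\frac12+iu,\psi)|^8}{(1+|u|)^{4n+2}}\,du+\begin{cases}Y(1+|t|)^{-2}&\text{if }\psi=|\cdot|^{-it},\\0&\text{otherwise.}\end{cases}
\]
By \eqref{eq:meas} and \eqref{eq:eight}, for all $U>0$ and $u\in\mathbb R$,
\begin{equation}\label{eq:Lmean}
\int\Big(1+\frac{C(\psi)}U\Big)^{-4}\cL_Y(\psi_u)^2\,d\psi\ll(1+|u|)^{4n}\big(U^2\log^{16}(2+U)+Y\big).
\end{equation}

\begin{lem}\label{lem:pole}
Let $a$ be alternating, with all sides at most $Y$. For any ideals $\fe,\fk$ and any Hecke character $\psi$,
\[
\sum_{(\fn,\fk)=1}a(\fe\fn)\psi(\fn)\ll\frac{\tau(\fe\fk)^{O(1)}}{\sqrt{|\fe|}}\,\cL_Y(\psi).
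\]
\end{lem}

\begin{proof}
We have
\[
\sum_{(\fn,\fk)=1}\frac{\sigma_\bs(\fe\fn)\psi(\fn)}{\sqrt{|\fn|}}=\beta(\bs)\prod_{i=1}^4L(\tfrac12+s_i,\psi),
\]
where $\beta$ is a product over $\fp\mid\fe\fk$. It is holomorphic and $\ll\tau(\fe\fk)^{O(1)}$ for $\tRe s_i\ge0$. Insert this in \eqref{eq:alt} and move each line in turn to $\tRe s_i=0$. The final integral is acceptable, by $\prod_i|L_i|\le\sum_i|L_i|^4$ and Cauchy--Schwarz.

Poles occur only if $\psi=|\cdot|^{-it}$, and they are at $s_i=\frac12-it$. Once we take the residue in one variable, $V(\bs)$ cancels the poles in the other three. Since $\widetilde f_i(\frac12-it)$ decays rapidly, each residue is $\ll\tau(\fe\fk)^{O(1)}|\fe|^{-1/2}Y^{1/2}(1+|t|)^{-1}$.
\end{proof}

Both theorems come from one proposition. Fix $0<\delta_1<\delta_2<1$, and put
\[
Z=\exp\big((\log Q)^{\delta_1}\big),\qquad X=(\log Q)^{\delta_2}.
\]
A quantity is \emph{negligible} if it is $O_A(Q^2(\log Q)^{-A})$ for every $A$. A smooth function $\Phi(y,\omega)$ is \emph{admissible} if it is supported where $yC(\omega)\asymp Q$ and $C(\omega)\ll Z$, and if it and each of its partial derivatives in $\log y$ and the $t_v$ is $O(1)$. Given such a $\Phi$ and an interval $\mathcal I$, write
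\[
\langle F\rangle=\int_{|\fq_\chi|\in\mathcal I}\Phi(|\fq_\chi|,\chi_\infty)F(\chi)\,d\chi,\qquad
\langle F\rangle_0=\sum_{|\fq|\in\mathcal I}\phi^*(\fq)\int\Phi(|\fq|,\omega)F(\fq,\omega)\,d\omega .
\]
Here $|\fq|\gg Q/Z$, so only entire $L$-functions occur.

\begin{prop}\label{prop:main}
For admissible $\Phi$, and uniformly in $\mathcal I$,
\[
\big\langle|L(\tfrac12,\chi)|^8\big\rangle=\langle\cP\rangle_0+O\big(Q^2X^{20}(\log\log Q)^4\big).
\]
\end{prop}

\section{Theta functions}\label{sec:theta}

Define
\[
\mathcal E(\alpha)=\Big\langle\overline\varepsilon_\chi^{\,4}\prod_{i=1}^8\Xi(\alpha_i,\chi)\Big\rangle-\Big\langle\sum_I\mathcal Q_I(\alpha)\Big\rangle_0 .
\]
This is symmetric in $\alpha$. By \eqref{eq:FE}, $\mathcal E(0)$ is the error in Proposition \ref{prop:main}. For $x\in\mathbb R^8$ let
\[
E(x)=\frac1{(2\pi i)^8}\int_{(0)}V(\alpha)\mathcal E(\alpha)e^{\alpha\cdot x}\,d\alpha .
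\]
Then $E$ is antisymmetric and decays exponentially, and $V(\alpha)\mathcal E(\alpha)=\int E(x)e^{-\alpha\cdot x}dx$. Applying the operator $V(\partial_\alpha)$ at $\alpha=0$ gives
\begin{equation}\label{eq:recover}
1!\,2!\cdots8!\ \mathcal E(0)=\int_{\mathbb R^8}E(x)V(x)\,dx .
\end{equation}

Put $\theta_\chi(x)=\frac1{2\pi i}\int_{(1)}\Xi(s,\chi)e^{sx}ds$. By \eqref{eq:FE}, $\theta_\chi(x)=\varepsilon_\chi\theta_{\cb}(-x)$. Hence
\[
E(x)=\langle W_\chi(x)\rangle-\sum_ID_I(x),
\]
where
\begin{gather*}
W_\chi(x)=\overline\varepsilon_\chi^{\,4}\,V(\partial_x)\prod_{i=1}^8\theta_\chi(x_i)=V(\partial_x)\prod_{i=1}^4\theta_\chi(x_i)\prod_{j=5}^8\theta_{\cb}(-x_j),\\
D_I(x)=\frac1{(2\pi i)^8}\int_{(0)}\langle V(\alpha)\mathcal Q_I(\alpha)\rangle_0\,e^{\alpha\cdot x}d\alpha .
\end{gather*}
Let $p_I$ be the point with coordinates $-\frac12\log Q$ on $I$ and $\frac12\log Q$ off $I$. Move each $\alpha_i$ to real part $\pm\frac15$, with sign opposite to that of the $i$th coordinate of $x-p_I$. The bound for $\mathcal A_\fq$ has bounded mean over $\fq$, and $\int C(\omega)^{-2}d\omega<\infty$. So \eqref{eq:g} and \eqref{eq:Z} give
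\begin{equation}\label{eq:D}
D_I(x)\ll Q^2\exp\big(-\tfrac15\|x-p_I\|_1\big).
\end{equation}

Next we separate the variables in $\theta_\chi$. For $C(\chi)\asymp Q$ we have
\[
\theta_\chi(x)=\sum_\fn\frac{\chi(\fn)}{\sqrt{|\fn|}}f_\chi\Big(\frac{|\fn|}{Q^{1/2}e^x}\Big),\qquad
f_\chi(u)=\frac1{2\pi i}\int_{(1)}g(s;|\fq_\chi|,\chi_\infty)\,Q^{-s/2}u^{-s}\,ds .
\]
Fix a smooth real $\eta$ supported in $[\frac12,2]$ with $\sum_{j\in\mathbb Z}\eta(u/2^j)^2=1$, and put $\eta_k(u)=\eta(u)u^{ik}$. Expanding $\eta(u)f_\chi(2^ju)$ as a Fourier series in $\log u$, we get
\begin{equation}\label{eq:window}
\theta_\chi(x)=\sum_{j,k\in\mathbb Z}c_{j,k}(|\fq_\chi|,\chi_\infty)\sum_\fn\frac{\chi(\fn)}{\sqrt{|\fn|}}\,\eta_k\Big(\frac{|\fn|}{2^jQ^{1/2}e^x}\Big).
\end{equation}
By \eqref{eq:g}, the function $c_{j,k}(y,\omega)$ and each of its derivatives in $\log y$ and the $t_v$ is
\begin{equation}\label{eq:c}
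\ll_A\min(2^{j/4},2^{-Aj})(1+|k|)^{-A}.
\end{equation}

\begin{prop}\label{prop:centre}
For $x\in\mathbb R^4$ let $w_\chi(x)=V(\partial_x)\prod_{i=1}^4\theta_\chi(x_i)$. Uniformly in $x$,
\[
\int_{C(\chi)\asymp Q,\ \fq_\chi\ne1}|w_\chi(x)|^2\,d\chi\ll Q^2(\log\log Q)^4 .
\]
\end{prop}

\begin{proof}
Since $|w_\chi(x)|=|w_{\cb}(-x)|$, we may assume $x_1+\dots+x_4\le0$. By \eqref{eq:window}, $w_\chi(x)$ is a sum of terms $\prod_ic_{j_i,k_i}\cdot S_a(\chi)$. Here $a$ is alternating and independent of $\chi$, and $M_a\le2^{j_1+\dots+j_4}Q^2$. Apply Minkowski's inequality, \eqref{eq:c}, and Lemmas \ref{lem:LS} and \ref{lem:l2}.
\end{proof}

\section{Splitting off the diagonal terms}

In this section and the next we show that, for alternating sequences, only the diagonal contributes.

\begin{prop}\label{prop:als}
Let $\Phi$ be admissible and let $a,b$ be alternating. Suppose that either
\begin{enumerate}
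\item[(i)] $|\log(M_a/M_b)|\ge X/100$, or
\item[(ii)] $M_a,M_b\le M:=Q^2e^{-X/100}$, and all eight sides are at most $Y:=Q^{9/10}$.
\end{enumerate}
Then, up to a negligible error,
\[
\big\langle S_a(\chi)S_b(\cb)\big\rangle=\Big\langle\sum_{(\fn,\fq)=1}a(\fn)b(\fn)\Big\rangle_0 .
\]
\end{prop}

\subsection{Truncation}
In case (ii) it is enough to prove the result without the interval $\mathcal I$, provided we allow the $k$th derivative of $\Phi$ in $\log y$ to have size $Z^k$. To see this, write $1_{\mathcal I}=w+O(w')$, where $w$ and $w'\ge0$ are smooth on the scale $1/Z$ in $\log y$, and $w'$ is supported within $O(1/Z)$ of the endpoints on that scale. Take an admissible $\Phi^+\ge|\Phi|$. The error on the left is bounded by the averages of $|S_a(\chi)|^2$ and $|S_b(\cb)|^2$ with weight $w'\Phi^+$. The smooth case applies to these averages. Their diagonal terms are $\ll Q^2Z^{-1}(\log Q)^{O(1)}$, and so is the error on the right.

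In both cases we now truncate $\widehat\Phi$, the transform in $\omega$. Let $\varphi$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, with $0\le\varphi\le1$. Define $\Phi_1$ by
\[
\widehat\Phi_1(y,\xi)=\widehat\Phi(y,\xi)\prod_v\varphi\Big(\frac{2\log|\xi_v|}{\log Z}\Big).
\]
Then $\Phi_1$ is the convolution of $\Phi$, in the $t_v$, with a Schwartz kernel of width $1/\log Z$. The kernel has integral $1$ and its higher moments vanish. By Taylor's formula,
\begin{equation}\label{eq:trunc}
\Phi(y,\omega)-\Phi_1(y,\omega)\ll_A(\log Z)^{-A}\big(1+yC(\omega)/Q\big)^{-4}.
\end{equation}
Both functions vanish unless $Q/Z\ll y\ll Q$, so no character $|\cdot|^{-it}$ occurs. By Lemma \ref{lem:pole} and \eqref{eq:Lmean}, replacing $\Phi$ by $\Phi_1$ changes the left side of Proposition \ref{prop:als} negligibly. The right side does not change, because $\widehat\Phi_1(y,1)=\widehat\Phi(y,1)$.

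By M\"obius inversion and Lemma \ref{lem:orth}, the left side has become
\begin{equation}\label{eq:opened}
\sum_{\substack{\fd,\fr\\|\fd\fr|\in\mathcal I}}\mu(\fd)\phi(\fr)\sum_{\substack{\fm=\xi\fn,\ \xi\equiv1\bmod\fr\\(\fm\fn,\fd\fr)=1}}a(\fm)b(\fn)\,\widehat\Phi_1(|\fd\fr|,\xi).
\end{equation}
The inner sum is over integral ideals $\fm,\fn$ and $\xi\in K^\times$, and only $Z^{-1}\le|\xi_v|\le Z$ contributes. In case (i) it is empty for large $Q$, and so is the diagonal. This proves case (i). From now on we assume (ii) and drop $\mathcal I$.

\subsection{The decomposition}
When $\fm=\xi\fn$, put $\fc=(\xi-1)\fn$. This ideal plays the role of $m-n$. It is integral, and it is zero exactly when $\xi=1$. If $\fr\mid\fc$, then $(\fm,\fr)=(\fn,\fr)$. The conditions on $\fr$ in \eqref{eq:opened} therefore say that $\fr\mid\fc$ and $(\fr,\fn)=1$. We use
\[
\phi(\fr)1_{(\fr,\fn)=1}=|\fr|\sum_{\fa\mid\fr}\frac{\mu(\fa)}{|\fa|}\sum_{\fg\mid(\fr,\fn)}\mu(\fg).
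\]
For $\fg\mid\fr$ and $u\in\mathbb R$, define
\[
\mathcal C_{\fd,\fg}(\fr;F,u)=\sum_{\substack{\fm=\xi\fn,\ \fr\mid\fc\\ \fg\mid\fn,\ (\fm\fn,\fd)=1}}a(\fm)b(\fn)|\fn|^{iu}\,\widehat F(\xi).
\]
Then \eqref{eq:opened} equals
\begin{equation}\label{eq:dag}
\sum_{\fd,\fa,\fg}\frac{\mu(\fd)\mu(\fa)\mu(\fg)}{|\fa|}\sum_{[\fa,\fg]\mid\fr}|\fr|\ \mathcal C_{\fd,\fg}\big(\fr;\Phi_1(|\fd\fr|,\cdot),0\big)=\mathcal D+\mathcal S+\mathcal G .
\end{equation}
Here $\mathcal D$ consists of the terms with $\xi=1$. The remaining terms belong to $\mathcal S$ if $\max(|\fd|,|\fa|,|\fg|)>Z$, and to $\mathcal G$ otherwise. Since $\phi^*=\mu*\phi$, the term $\mathcal D$ is exactly the right side of Proposition \ref{prop:als}.

\section{Bounding the off-diagonal terms}

\begin{lem}\label{lem:C}
For any Schwartz function $F$,
\[
\mathcal C_{\fd,\fg}(\fr;F,u)\ll\frac1{\phi(\fr)}\sum_{\ff\mid\fr/\fg}\tau(\fd\fr/\ff)^{O(1)}\int_{\fq_\psi=\ff}|F(\psi_\infty)|\,\cL_Y(\psi)\cL_Y(\psi_u)\,d\psi .
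\]
\end{lem}

\begin{proof}
Sort the terms by $\fe=(\fn,\fr)$, so that $\fg\mid\fe$ and $(\fe,\fd)=1$. Then $\fm/\fe$ and $\fn/\fe$ are prime to $\fd\fr/\fe$, and $\fr\mid\fc$ means $\xi\equiv1\bmod\fr/\fe$. Apply Lemma \ref{lem:orth} with modulus $\fr/\fe$. For a character of conductor $\ff$, bound both Dirichlet polynomials by Lemma \ref{lem:pole} with $\fk=\fd\fr/(\fe\ff)$. Finally use $|\fe|\phi(\fr/\fe)\ge\phi(\fr)$, and note that at most $\tau(\fr/\ff)$ ideals $\fe$ occur for each $\ff$.
\end{proof}

\subsection{The sum $\mathcal S$}
Write $\fr=\ff\fg\fj$ in Lemma \ref{lem:C}. By \eqref{eq:trunc},
\[
\Phi_1(|\fd\fr|,\psi_\infty)\ll\big(1+|\fd\fg\fj|C(\psi)/Q\big)^{-4}.
\]
Hence \eqref{eq:Lmean} gives
\begin{align*}
\sum_{\fg\mid\fr}|\fr|\,\big|\mathcal C_{\fd,\fg}\big(\fr;\Phi_1(|\fd\fr|,\cdot),0\big)\big|
&\ll(\log Q)^{O(1)}\sum_{|\fj|\ll Q/|\fd\fg|}\tau(\fd\fg\fj)^{O(1)}\Big(\frac{Q^2}{|\fd\fg\fj|^2}+Y\Big)\\
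&\ll\big(\tau(\fd\fg)\log Q\big)^{O(1)}\Big(\frac{Q^2}{|\fd\fg|^2}+\frac{QY}{|\fd\fg|}\Big).
\end{align*}
The terms with $\xi=1$ satisfy the same bound on their own. Indeed, $\widehat\Phi_1(y,1)\ll(Q/y)(\log Q)^r$ by \eqref{eq:meas}, and $\sum_{\fg\mid\fn}|a(\fn)b(\fn)|\ll(\tau(\fg)\log Q)^{O(1)}/|\fg|$.

It remains to sum over $\fa$, and over $|\fd\fg|\ll Q$. We always have $\sum_{\fa\mid\fr}|\fa|^{-1}\ll\log Q$. So the terms with $|\fd\fg|>Z$ contribute $\ll(Q^2Z^{-1/2}+QY)(\log Q)^{O(1)}$. For the terms with $|\fa|>Z$, put $\lambda=1/\log\log Q$. As $\fr$ has $O(\log Q)$ prime factors,
\[
\sum_{\fa\mid\fr,\ |\fa|>Z}\frac{\mu^2(\fa)}{|\fa|}\le Z^{-\lambda}\prod_{\fp\mid\fr}\big(1+|\fp|^{\lambda-1}\big)\ll Z^{-\lambda}\log Q\ll_A(\log Q)^{-A}.
\]
Thus $\mathcal S$ is negligible.

\subsection{The complementary divisor}
Fix $\fd,\fa,\fg$ of norm at most $Z$, and put $\fk=[\fa,\fg]$. Since $\fc\ne0$ in $\mathcal G$, we may write $\fc=\fr\fh$ and sum over $\fh$ in place of $\fr$. The condition $\fk\mid\fr$ becomes $\fk\fh\mid\fc$. The weight becomes $|\fd|^{-1}y\,\widehat\Phi_1(y,\xi)$, where
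\[
y=|\fd\fr|=\frac{|\fd|\,|\fn|\,|N(\xi-1)|}{|\fh|}
\]
and $N$ is the norm from $K$ to $\mathbb Q$, extended to $K_\infty$.

Insert the partition of unity $\prod_v\eta(T_v|\xi_v-1|)^2$, where the $T_v$ are integer powers of $2$, and put $T=\prod_vT_v^{d_v}$. Also restrict $\fh$ to a dyadic range $|\fk\fh|\asymp H$. From $|\xi_v|\le Z$ and $y\gg Q/Z$ we get
\begin{equation}\label{eq:HT}
T_v\gg Z^{-1},\qquad HT\ll Z^4M/Q .
\end{equation}
In particular there are $(\log Q)^{O(1)}$ choices of $H$ and the $T_v$.

By Mellin inversion in $y$,
\[
y\,\widehat\Phi_1(y,\xi)=Q\int_{-\infty}^\infty h_u(\xi)\,y^{iu}\,du .
\]
The function $h_u$ is supported in $Z^{-1}\le|\xi_v|\le Z$. It and its derivatives of order at most $A$ are $\ll Z^{O_A(1)}(1+|u|)^{-A}$. Define $F_u$ by
\[
\widehat F_u(\xi)=h_u(\xi)\,|N(\xi-1)|^{iu}\prod_v\eta(T_v|\xi_v-1|)^2 .
\]
This function vanishes near $\xi=1$. So the part of $\mathcal G$ under consideration is at most
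\begin{equation}\label{eq:piece}
Q\int_{-\infty}^\infty\sum_{|\fk\fh|\asymp H}|\mathcal C_{\fd,\fg}(\fk\fh;F_u,u)|\,du .
\end{equation}

The support of $\widehat F_u$ has Haar measure $\ll Z^{O(1)}/T$. Each invariant derivative at the place $v$ costs at most $Z^{O(1)}(1+|u|)T_v$. Integrating by parts up to $4d_v$ times at each place gives
\[
F_u(\omega)\ll\frac{Z^{O(1)}}{T}(1+|u|)^{-4n-2}\Big(1+\frac{C(\omega)}T\Big)^{-4}.
\]
Now apply Lemma \ref{lem:C}, and write $\fk\fh=\ff\fj$. Then $C(\psi_\infty)/T\asymp C(\psi)|\fj|/(HT)$. By \eqref{eq:Lmean} and \eqref{eq:HT}, the quantity \eqref{eq:piece} is
\[
\ll\frac{QZ^{O(1)}}{HT}\sum_{|\fj|\ll H}\tau(\fj)^{O(1)}\Big(\frac{H^2T^2}{|\fj|^2}+Y\Big)\ll QZ^{O(1)}(HT+Y)\ll Z^{O(1)}(M+QY).
\]
There are $Z^{O(1)}$ choices of all the parameters, so
\[
\mathcal G\ll Z^{O(1)}\big(Q^2e^{-X/100}+Q^{19/10}\big).
\]
This is negligible because $\delta_1<\delta_2<1$. Proposition \ref{prop:als} is proved.

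\section{Conclusion of the proof of Theorem \ref{thm:1}}

We first show that $E(x)$ is concentrated near the origin. Write $|x|=\max_i|x_i|$.

\begin{lem}\label{lem:far}
The integral $\int_{|x|\ge X}|E(x)V(x)|\,dx$ is negligible.
\end{lem}

\begin{proof}
By \eqref{eq:g} and the functional equation, $\theta_\chi(x)$ and each of its derivatives is $\ll_A(Q^{1/2}e^{-|x|})^A$ for $A\ge1$. Together with \eqref{eq:D}, this gives $E(x)\ll Q^2e^{-|x|/300}$ for $|x|\ge0.51\log Q$. So it suffices to show that $E(x)$ is negligible, uniformly for $X\le|x|\le0.51\log Q$.

By antisymmetry we may assume $x_1\le\dots\le x_8$. Let $I_0=\{1,2,3,4\}$. If $I\ne I_0$, there are $i\in I$ and $j\notin I$ with $x_j\le x_i$. Then $\|x-p_I\|_1\ge\log Q$, and so $D_I(x)\ll Q^{9/5}$.

Insert \eqref{eq:window} in the second formula for $W_\chi(x)$. Factor
\begin{equation}\label{eq:fact}
V(\partial_x)=V(\partial_1,\dots,\partial_4)\,V(\partial_5,\dots,\partial_8)\,V'(\partial),\qquad V'(\partial)=\prod_{i\le4<j}(\partial_i-\partial_j),
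\end{equation}
and expand $V'$ into monomials. This writes $W_\chi(x)$ as a combination of terms $S_a(\chi)S_b(\cb)$ with $a$ and $b$ alternating. The sides are $2^{j_i}Q^{1/2}e^{x_i}$ for $i\le4$, and $2^{j_i}Q^{1/2}e^{-x_i}$ for $i>4$. We absorb the eight coefficients $c_{j_i,k_i}$ into $\Phi$. By \eqref{eq:c} the result is a small multiple of an admissible weight, and errors may be summed over the $j_i$ and $k_i$. By Mellin inversion and \eqref{eq:Z}, the diagonal terms of all these averages add up to $D_{I_0}(x)$.

The terms with some $|j_i|>X/100$ are negligible, by \eqref{eq:c}, Lemma \ref{lem:pole} and \eqref{eq:Lmean}. So are their diagonals, by Lemma \ref{lem:l2}. For the other terms,
\[
\Big|\log\frac{M_a}{Q^2}-\sum_{i\le4}x_i\Big|\le0.03X,\qquad\Big|\log\frac{M_b}{Q^2}+\sum_{j>4}x_j\Big|\le0.03X .
\]
Let $\ell=x_1+\dots+x_8$. If $|\ell|\ge X/10$, we are in case (i) of Proposition \ref{prop:als}. Otherwise,
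\[
\sum_{j>4}x_j-\sum_{i\le4}x_i\ge x_8-x_1\ge|x|-|\ell|/8\ge0.9X,
\]
so both $\sum_{i\le4}x_i$ and $-\sum_{j>4}x_j$ are at most $-0.4X$. Moreover,
\[
5x_4\le\ell-x_1-x_2-x_3\le1.55\log Q,
\]
and the same bound holds for $-5x_5$. All sides are therefore at most $Q^{0.81+o(1)}$, and we are in case (ii). In either case $\langle W_\chi(x)\rangle-D_{I_0}(x)$ is negligible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
By Lemma \ref{lem:far}, we may insert the factor $\prod_i\varphi(x_i/X)$ in \eqref{eq:recover} with negligible error. On its support each $D_I(x)$ is $O(Q^{9/5})$, by \eqref{eq:D}. It remains to bound
\[
\int\langle W_\chi(x)\rangle\,V(x)\prod_i\varphi(x_i/X)\,dx .
\]
By \eqref{eq:fact},
\[
W_\chi(x)=\overline\varepsilon_\chi^{\,4}\,V'(\partial)\big(w_\chi(x_1,\dots,x_4)\,w_\chi(x_5,\dots,x_8)\big).
\]
Integrate by parts to move $V'(\partial)$ onto $V(x)\prod_i\varphi(x_i/X)$. Since $V$ has degree $28$ and $V'$ has degree $16$, the resulting function is $O(X^{12})$. Its support has volume $O(X^8)$. Cauchy--Schwarz and Proposition \ref{prop:centre} now give the bound $Q^2X^{20}(\log\log Q)^4$.
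\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Use smooth dyadic partitions to split $\Phi(\omega)$ into pieces with $C(\omega)\asymp T'$ and $yC(\omega)\asymp Q'$. Only $Q'\ll QT'$ is relevant.

If $T'\le T(\log Q)^{10}$ and $Q'\ge Q^{1/2}$, the piece is $(1+T'/T)^{-4}$ times a weight admissible for $Q'$. Apply Proposition \ref{prop:main} with $\mathcal I=(0,Q]$ and $\delta_2$ small. The error is $\ll(1+T'/T)^{-4}Q'^2(\log Q)^\epsilon$, and these errors sum to $O(Q^2T^2(\log Q)^\epsilon)$.

For any other piece, both sides of the asymptotic are $\ll(1+T'/T)^{-4}Q'^2\log^{16}(2+Q')$, by \eqref{eq:eight} and \eqref{eq:lead}. These bounds sum to $O(Q^2T^2)$.
\end{proof}

\section{The family ordered by analytic conductor}

For Theorem \ref{thm:2} we must bound the characters that Proposition \ref{prop:main} does not cover.

\begin{lem}\label{lem:tail}
We have
\[
\int_{C(\chi)\asymp Q,\ C(\chi_\infty)\ge Z}|L(\tfrac12,\chi)|^8\,d\chi\ll Q^2(\log Q)^{15-8\delta_1+\epsilon}.
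\]
\end{lem}

\begin{proof}
Let $\|\cdot\|$ be the $L^2$ norm on this set. Here $|\fq_\chi|\ll Q/Z$, so Lemma \ref{lem:LS} holds with the factor $Q^2/S^2+|\fn|$, where $S=Z^{1/(2n)}$. By \eqref{eq:afe}, it suffices to bound $\|\sum a(\fn)\chi(\fn)\|^2$ for the sequences $a$ of Lemma \ref{lem:eight}.

Put $z=S^{1/(\log\log Q)^2}$. Write $\fn=\fs\fn'$, where $\fs$ collects the prime factors of norm at most $z$. By Lemma \ref{lem:LS} and Rankin's trick with exponent $1/\log z$, the terms with $|\fs|>S$ have squared norm
\[
\ll Q^2(\log Q)^{16}\sum_{|\fs|>S}\frac{\tau_4(\fs)^2}{|\fs|}\ll Q^2(\log Q)^{O(1)}e^{-(\log\log Q)^2},
\]
which is negligible.

Now fix $\fs$ with $|\fs|\le S$. The standard upper bound for nonnegative multiplicative functions \cite[Theorem III.3.5]{Te}, applied to $m\mapsto\sum_{|\fn'|=m}\tau_4(\fn')^2$, gives
\[
\sum_{|\fn'|\le x}\tau_4(\fn')^2\ll\frac x{\log x}\sum_{|\fn'|\le x}\frac{\tau_4(\fn')^2}{|\fn'|}\ll\frac{x(\log x)^{15}}{(\log z)^{16}}\qquad(x\ge z).
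\]
Discard $\chi(\fs)$ and apply Lemma \ref{lem:LS} to the sum over $\fn'$ alone. This yields
\begin{align*}
\Big\|\sum_{\fn'}a(\fs\fn')\chi(\fs\fn')\Big\|^2
&\ll\frac{\tau_4(\fs)^2}{|\fs|}\Big(\frac{Q^2}{S^2}(\log Q)^{16}+\frac{Q^2}{|\fs|}\,\frac{(\log Q)^{15}}{(\log z)^{16}}\Big)\\
&\ll\frac{\tau_4(\fs)^2}{|\fs|^2}\,\frac{Q^2(\log Q)^{15}}{(\log z)^{16}}.
\end{align*}
Since $\sum_\fs\tau_4(\fs)/|\fs|\ll(\log z)^4$, the triangle inequality bounds the squared norm of the terms with $|\fs|\le S$ by $O(Q^2(\log Q)^{15}(\log z)^{-8})$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
The weight $\Psi(yC(\omega)/Q)\,\varphi(C(\omega)/Z)$ is admissible. Proposition \ref{prop:main} evaluates its contribution with error $O(Q^2(\log Q)^{20\delta_2+\epsilon})$. Lemma \ref{lem:tail} bounds the rest of the moment. By \eqref{eq:lead} and \eqref{eq:meas}, the rest of the main term is
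\[
\ll Q^2(\log Q)^{16}\int_{C(\omega)\ge Z}\frac{d\omega}{C(\omega)^2},
\]
which is negligible. Take $\delta_1=15/28$, so that $20\delta_1=15-8\delta_1=75/7$, and take $\delta_2$ close to $\delta_1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We have $\sum_{k\ge1}\phi^*(\fp^k)|\fp|^{-2k}=|\fp|^{-1}-|\fp|^{-2}-|\fp|^{-3}$. Comparison with $\zeta_K$ therefore gives
\[
\sum_{|\fq|\le y}\phi^*(\fq)\prod_{\fp\mid\fq}B_\fp^{-1}\sim b_Ky^2 .
\]
By \eqref{eq:lead} and dominated convergence, the main term in Theorem \ref{thm:2} is the right side of the corollary multiplied by $2\int_0^\infty\Psi(u)u\,du+o(1)$. Approximate the indicator function of $[\delta,1]$ from above and below by smooth functions $\Psi$. By \eqref{eq:eight}, the range $C(\chi)\le\delta Q$ contributes $O(\delta^2Q^2(\log Q)^{16})$. Letting $\delta\to0$ completes the proof.
\end{proof}

\end{document}
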